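# Adiabatic limits of Hermitian–Yang–Mills connections in arbitrary rank and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nishinou associated a Lagrangian multisection of the mirror to a sequence of rank two Hermitian–Yang–Mills connections on a collapsing two-dimensional Kähler torus. We extend this to every rank and dimension. The limit is a real-analytic Lagrangian outside a closed rectifiable set of codimension two. For elliptic surfaces, including tori and K3 surfaces, we also prove smooth convergence of the connections outside finitely many fibres, with no assumption on the spectral covers. On two-dimensional tori the limit equips the Lagrangian with a flat bundle.

## 1. Introduction

Fukaya [F, Conjecture 5.5] predicted that Hermitian–Yang–Mills (HYM) connections on a collapsing Calabi–Yau torus fibration become fibrewise flat outside a set of codimension two in the base, and that the limit defines a Lagrangian in the mirror. To my knowledge, the best previous results are the following.

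* Nishinou [N] constructed the Lagrangian for rank two bundles on tori of complex dimension two. He proved smooth convergence of the trace-free connections outside countably many fibres, assuming that the limiting spectral cover is reduced (his assumption (B)). He left open the construction of a flat line bundle on the Lagrangian. Wehrheim [W] then proved energy quantization for the relevant bubbles.
* Datar and Jacob [DJ] proved convergence on generic fibres for a fixed holomorphic bundle on an elliptic K3 surface.
* Datar, Jacob and Zhang [DJZ] treated $SU(r)$ connections on projective elliptic K3 surfaces with a section and singular fibres of types $I_1$ and $II$. Under non-degeneracy assumptions on the spectral covers, they proved $W^{1,p}$ convergence outside finitely many fibres and related the limit to a flat $U(1)$ connection on the multisection.
* Fu and Zhang [FZ] obtained asymptotics to all orders for particular rank two bundles defined by smooth double spectral covers.
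* In higher dimensions, Chen [C] treated rank one.

### 1.1 Tori of any dimension

Let $n\ge2$. Let $B$ and $T=\mathbb R^n/\Gamma$ be flat $n$-tori with Euclidean coordinates $x$ and $y$. Give $X=B\times T$ the complex coordinates $x_j+i\varepsilon y_j$ and the Kähler form $\omega_\varepsilon=\varepsilon\sum dx_j\wedge dy_j$. The mirror is
$$X^\vee=B\times T^\vee,\qquad T^\vee=\mathbb R^n/2\pi\Gamma^*,\qquad \omega^\vee=\sum dx_j\wedge d\xi_j .$$
For $n=2$ this is Nishinou's setting, since his Calabi–Yau metrics are flat.

Fix a smooth Hermitian bundle $E\to X$ of rank $r$. Let $\varepsilon_k\to0$, and let $A_k$ be a HYM connection on $E$ for the parameter $\varepsilon_k$. Then $\sum_jF_{A_k}(\partial_{x_j},\partial_{y_j})=i\kappa\,\mathrm{Id}$. The constant $\kappa$ is topological, and vanishes exactly when $\deg E=0$. For $\gamma\in\Gamma$, let $U_\gamma(x,y)$ be parallel transport along the segment from $(x,y+\gamma)$ to $(x,y)$.

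**Theorem 1.** *After passing to a subsequence, there are a map $u=[u_1,\dots,u_r]\in W^{1,2}(B,\operatorname{Sym}^rT^\vee)$ and a closed set $Z\subset B$ with the following properties.*

*(a) The fibre components $F_{A_k}(\partial_{y_j},\partial_{y_l})$ are $O(\varepsilon_k)$ in $L^2(dx\,dy)$, and $\operatorname{tr}U_\gamma\to\sum_ae^{i\gamma\cdot u_a}$ in $L^2(dx\,dy)$ for every $\gamma$.*

*(b) $Z$ is countably $(n-2)$-rectifiable. Over $B\setminus Z$ the graph of $u$ is an embedded real-analytic Lagrangian with locally constant multiplicities. Each sheet is locally $\xi=d\varphi$ with $\Delta\varphi=\kappa$.*

*(c) If $n=2$, then $u$ is continuous on $B$ and $Z$ is finite. If also $\deg E=0$, the Lagrangian is special.*

For $n\geq3$, the equation $\Delta\varphi=\kappa$ is the linearized special Lagrangian equation.

### 1.2 Elliptic surfaces

Let $f:X\to B$ be a smooth projective elliptic surface with a section. Over a small disc $D$ of regular values, write $f^{-1}D=D\times\mathbb R^2/\mathbb Z^2$, with holomorphic coordinates $z$ and $y_1+\tau(z)y_2$. A *semi-flat* Kähler form is $\chi+\varepsilon^2dy_1\wedge dy_2$, where $\chi$ is an area form on $D$.

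Call Kähler forms $\omega_k$ on $X$ *asymptotically semi-flat* if there are $\varepsilon_k\to0$ such that each regular value has a chart, independent of $k$, in which
$$\omega_k=\chi_k+\varepsilon_k^2\,dy_1\wedge dy_2+O(\varepsilon_k^\infty)\quad\text{in every }C^l .$$
Here the $\chi_k$ are required to be uniformly positive and bounded in $C^\infty$.

The collapsing Ricci-flat metrics on elliptic K3 surfaces used in [DJZ] have this property. Indeed, by [GTZ, Proposition 3.1 and §4], after a fixed translation they equal $\varepsilon^2dy_1\wedge dy_2$ plus an $i\partial\bar\partial$-exact form. They are also uniformly positive and bounded in $C^\infty$ in the coordinates $(z,\varepsilon y)$. Their fibre averages are therefore semi-flat, and the remainder is $O(\varepsilon^\infty)$ by repeated use of the Poincaré inequality on the fibres.

For a holomorphic function $\lambda=i(\tau\xi_1-\xi_2)$ on $D$, with $\xi_1,\xi_2$ real, let $L_\lambda$ be the trivial line bundle with connection $d+i\xi_1dy_1+i\xi_2dy_2$. It is anti-self-dual (ASD) for every semi-flat metric. A semistable bundle of degree zero on a fibre has Jordan–Hölder factors $L_{\lambda_1},\dots,L_{\lambda_r}$. Its *spectral values* $\lambda_a$ are determined modulo $\Pi=2\pi i(\mathbb Z+\tau\mathbb Z)$.

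**Theorem 2.** *Let $\omega_k$ be asymptotically semi-flat, and let $E$ be a Hermitian bundle of any rank with degree zero on the fibres. Let $\beta$ be a closed real 2-form with zero integral on the fibres, for example $\beta=0$. Let $A_k$ be unitary connections on $E$ such that $F_{A_k}-i\beta\,\mathrm{Id}$ is ASD for $\omega_k$. After passing to a subsequence, there is a finite set $S\subset B$ such that the following hold.*

*(a) Modulo gauge, $A_k$ converges in $C^\infty$ on compact subsets of $f^{-1}(B\setminus S)$, with respect to a fixed metric, to a connection $A_\infty$.*

*(b) Each point of $B\setminus S$ has a chart $D$ in which, for $db=\beta$,*
$$A_\infty-ib\;\cong\;\bigoplus_I L_{\mu_I}\otimes f^*(W_I,\nabla^I).$$
*The summands correspond to the classes of spectral values that stay within $O(\varepsilon_k)$ of each other. The rescaled fibre holonomies yield trace-free skew-Hermitian endomorphisms $\Phi_{I,1},\Phi_{I,2}$ of $W_I$ such that*
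$$\nabla^I+\Phi_{I,1}\,dy_1'+\Phi_{I,2}\,dy_2'$$
*is ASD on $(D\times\mathbb R^2,\ \lim\chi_k+dy'_1\wedge dy'_2)$. In particular, $\nabla^I$ is flat if $W_I$ has rank one.*

For constant $\tau$, the equations in (b) are Hitchin's equations.

**Corollary 3.** *In Theorem 1, let $n=2$. A subsequence of $A_k$ converges smoothly modulo gauge outside the fibres over a finite set $S$. The limit determines:*

* *a finite covering $\Sigma\to B\setminus S$;*
* *a Lagrangian immersion $\Sigma\to X^\vee$ onto the graph of $u|_{B\setminus S}$;*
* *a bundle $W\to\Sigma$ with a flat complex connection and a harmonic metric.*

*The ranks of $W$ above a point of the graph add up to its multiplicity. On sheets of multiplicity one, $W$ is a flat $U(1)$ bundle.*

### 1.3 What is new

Theorem 1 removes the restrictions on rank and dimension from Nishinou's main theorem. Theorem 2 removes the spectral hypotheses of [N] and [DJZ] and the restriction on singular fibres, and improves the convergence in [DJZ] to $C^\infty$. Corollary 3 supplies the flat bundle, including in the non-reduced case. For $n\ge3$ we do not claim pointwise curvature bounds or smooth convergence of the connections.

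Several ideas come from other settings. Section 3 uses the Hardy–BMO method of [CLMS] and [E], and a calibration argument as in [Sp]. Li [L] also extracts multivalued harmonic limits through a continuity equation, in a problem about monopoles. The projection estimate in Section 5 follows the asymptotic orthogonality method of Simpson and Mochizuki [M]. Sagman and Smillie [SS] found a comparable residual Hitchin system along rays of Higgs bundles.

We pass to subsequences freely and usually suppress $k$. Constants are independent of $k$, and $\int_T$ denotes the average over a fibre. Standard compactness and interior estimates for connections are taken from [U] and [DK].

## 2. The limiting multisection

In Sections 2 and 3 we work in the setting of Theorem 1.

### 2.1 Energy and monotonicity

Put $F^0=F-\frac{i\kappa}{n}\sum dx_j\wedge dy_j$, and set
$$P_{jl}=F^0(\partial_{x_j},\partial_{y_l}),\qquad Q_{jl}=F(\partial_{y_j},\partial_{y_l}).$$
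The HYM equations are
$$P_{jl}=P_{lj},\qquad \sum_jP_{jj}=0,\qquad F(\partial_{x_j},\partial_{x_l})=\varepsilon^{-2}Q_{jl}.\tag{2.1}$$
Define
$$e_k(x)=\int_T\sum_{j,l}\big(|P_{jl}|^2+\varepsilon^{-2}|Q_{jl}|^2\big).$$
By (2.1), $\int_Be_k$ is a fixed multiple of $\int_X\operatorname{tr}(F^0\wedge F^0)\wedge\omega_1^{n-2}$, so it is independent of $k$. In particular $\|Q\|_{L^2}=O(\varepsilon)$. We may assume that $e_k\,dx\rightharpoonup\mu$ as measures and $e_k^{1/2}\rightharpoonup G$ in $L^2$. Then $G^2dx\le\mu$.

The form $F^0$ is covariantly closed and coclosed, so its stress-energy tensor is divergence-free. Averaging over $T$ gives $\operatorname{div}(R-\frac12e_k\mathrm{Id})=0$, where
$$R_{jm}=\int_T\sum_l\big(\langle P_{jl},P_{ml}\rangle+\varepsilon^{-2}\langle Q_{jl},Q_{ml}\rangle\big).$$
Here $R\ge0$ and $\operatorname{tr}R=e_k$. Testing with the radial vector field gives
$$\frac{d}{d\rho}\Big(\rho^{2-n}\int_{B_\rho}e_k\Big)=2\rho^{2-n}\int_{\partial B_\rho}R(\nu,\nu)\ge0 .$$
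Hence, below the injectivity radius,
$$\rho^{2-n}\mu(B_\rho(x))\ \text{ is nondecreasing in }\rho.\tag{2.2}$$

### 2.2 Holonomy

For a coordinate vector field $v$, the variation of holonomy is
$$\nabla_vU_\gamma=\Big(\int_0^1\mathcal T_tF(v,\gamma)\,dt\Big)U_\gamma,\tag{2.3}$$
where $\mathcal T_t$ transports endomorphisms from $y+t\gamma$ to $y$. Set $w_\gamma=\int_T\operatorname{tr}U_\gamma$. Since $U_\gamma$ is parallel in the direction $\gamma$, taking the trace of (2.3) and averaging gives
$$\partial_{x_j}w_\gamma=\sum_l\gamma_l\int_T\operatorname{tr}\big(F(\partial_{x_j},\partial_{y_l})U_\gamma\big).\tag{2.4}$$
Thus $w_\gamma$ is bounded in $W^{1,2}(B)$. We may assume that every $w_\gamma$ converges in $L^2$.

By (2.3) and the Poincaré inequality on $T$, $\|\operatorname{tr}U_\gamma-w_\gamma\|_{L^2}=O(\varepsilon)$. The holonomy around a triangle differs from the identity by at most the integral of the curvature norm over it. Therefore also
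$$\|U_\gamma U_{\gamma'}-U_{\gamma+\gamma'}\|_{L^2}=O(\varepsilon).\tag{2.5}$$

Pass to a subsequence along which all these convergences hold almost everywhere. At almost every $(x,y)$, the matrices $U_\gamma(x,y)$ then subconverge to a unitary representation of $\Gamma$ with character $\lim w_\gamma(x)$. Hence
$$\lim w_\gamma(x)=\sum_ae^{i\gamma\cdot u_a(x)}$$
for a unique $u(x)\in\operatorname{Sym}^rT^\vee$, and $u$ is measurable. This proves (a).

### 2.3 The derivative of $u$

For a trigonometric polynomial $p=\sum c_\gamma e^{i\gamma\cdot\xi}$, put $p(U)=\sum c_\gamma U_\gamma$. By (2.5),
$$\int_T|p(U)|^2\to\sum_a|p(u_a)|^2\quad\text{in }L^1(B).$$
Let $V_{jl}(p)$ be the weak $L^2$ limit of $-i\int_T\operatorname{tr}(P_{jl}\,p(U))$. For any trigonometric polynomials $p_{jl}$, the Cauchy–Schwarz inequality passes to the limit and gives
$$\Big|\sum_{j,l}V_{jl}(p_{jl})\Big|\le G\Big(\sum_{a,j,l}|p_{jl}(u_a)|^2\Big)^{1/2}\quad\text{a.e.}$$

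Apply this to the countably many polynomials with coefficients in $\mathbb Q(i)$. At almost every $x$ we obtain matrices $H_a$, with $H_a=H_b$ whenever $u_a=u_b$, such that
$$V_{jl}(p)=\sum_a(H_a)_{jl}\,p(u_a),\qquad \sum_a|H_a|^2\le G^2.$$
By (2.1), each $H_a$ is symmetric and trace-free. The limit of (2.4) is
$$\partial_j\sum_ap(u_a)=\sum_{a,l}\big(H_a+\tfrac\kappa n\mathrm{Id}\big)_{jl}\,(\partial_lp)(u_a).\tag{2.6}$$

Let $\mathcal G$ be the usual $\ell^2$ matching distance on $\operatorname{Sym}^r$, and let $\mathcal M$ be the Hardy–Littlewood maximal operator. If $p$ is real and 1-Lipschitz, (2.6) bounds the gradient of $\sum_a p(u_a)$ by $C(G+1)$. Apply the pointwise maximal inequality for Sobolev functions to a countable dense family of such $p$. Kantorovich duality then gives, off a null set,
$$\mathcal G(u(x),u(x'))\le C|x-x'|\big(1+\mathcal MG(x)+\mathcal MG(x')\big).$$
Thus $u\in W^{1,2}$.

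Such a map is approximately differentiable almost everywhere and obeys the chain rule [DS1, Chapter 2]; here we embed $T^\vee$ in a Euclidean space. Compare the chain rule with (2.6), using polynomials with prescribed gradients at the distinct points $u_a(x)$. This yields
$$Du_a=H_a+\tfrac\kappa n\mathrm{Id},\qquad H_a=H_a^{\mathsf T},\qquad\operatorname{tr}H_a=0,\qquad \sum_a|H_a|^2dx\le\mu.\tag{2.7}$$

## 3. Regularity of the multisection

The difficulty is that $u$ need not be known to lift to $\mathbb R^n$ until it is known to be continuous. We use the following results on maps into $\operatorname{Sym}^r\mathbb R^n$.

**(Q1)** Dirichlet minimizers with a prescribed Sobolev trace exist. There is $\alpha=\alpha(n,r)>0$ such that a minimizer $w$ with $W^{1,2}$ boundary values satisfies
$$\operatorname{Dir}(w,B_\rho)\le\frac{\rho}{n-2+\alpha}\operatorname{Dir}(w,\partial B_\rho).$$
See [DS1, Theorem 0.8 and Proposition 3.10].

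**(Q2)** Outside a relatively closed singular set, a minimizer is locally a sum of harmonic sheets, any two of which are disjoint or identical [A, DS1]. The singular set is countably $(n-2)$-rectifiable [DMSV], and discrete if $n=2$ [DS1, Theorem 0.12].

**(Q3)** For a bounded $W^{1,2}$ map $v$ and a smooth 1-form $\sigma$, we have $d(v^*\sigma)=v^*d\sigma$ in distributions, where pullbacks are summed over sheets. For Lipschitz maps this is the boundary formula for graphs [DS2]. The general case follows by Lipschitz approximation [DS1].

Define
$$J(v)=\sum_a\big(\operatorname{tr}((Dv_a)^2)-(\operatorname{tr}Dv_a)^2\big)=-\sum_{j,l}v^*(d\xi_j\wedge d\xi_l)(\partial_j,\partial_l).$$
Then $J(v)\le|Dv|^2$, with equality exactly when every $Dv_a$ is symmetric and trace-free. By (Q3), $\int J(v)$ is unchanged by bounded, compactly supported modifications of $v$. A minimizer with bounded trace can be taken bounded, by projecting onto a ball.

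**Lemma 3.1.** *Suppose $v:\mathbb R^n\to\operatorname{Sym}^r\mathbb R^n$ is bounded, locally $W^{1,2}$, and constant outside a ball. Then the Hardy space norm of $J(v)$ is at most $C(n,r)\int|Dv|^2$.*

*Proof.* Fix $q\in\operatorname{Sym}^r\mathbb R^n$. We first construct a primitive $\sigma$ of $d\xi_j\wedge d\xi_l$ that vanishes at all points of $q$ and has Lipschitz constant at most $C(n,r)$.

Start with an affine primitive vanishing at $q_1$. Suppose $\sigma$ vanishes at $q_1,\dots,q_{m-1}$, and let $s>0$ be the distance from a new point $q_m$ to these. Subtract from $\sigma$ the exact form
$$d\big[\vartheta((\xi-q_m)/s)\,\langle\sigma(q_m),\xi-q_m\rangle\big],$$
where $\vartheta$ is a cutoff supported in the open unit ball and equal to 1 near 0. The result vanishes at $q_1,\dots,q_m$. Since $|\sigma(q_m)|\le s\operatorname{Lip}\sigma$, the Lipschitz constant grows by a bounded factor. This completes the construction.

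Let $\phi_\rho$ be a standard mollifier and put $p=2n/(n+1)$. Choose $q$ to be a mean of $v$ on $B_\rho(x)$. By (Q3), Hölder's inequality and the Sobolev–Poincaré inequality of [DS1],
$$|\phi_\rho*J(v)|(x)\le C\rho^{-n-1}\int_{B_\rho(x)}\mathcal G(v,q)|Dv|\le C\big(\mathcal M(|Dv|^p)(x)\big)^{2/p}.$$
Take the supremum over $\rho$ and integrate. Since $2/p>1$, the maximal theorem finishes the proof. ∎

There is $c>0$ with the following property. For every $q\in\operatorname{Sym}^rT^\vee$ there is a smooth map $\Psi_q:T^\vee\to\mathbb R^n$, with $|D\Psi_q|\le C$, that is a section of $\mathbb R^n\to T^\vee$ on the $c$-neighbourhood of the points of $q$. To construct it, cut each circle factor in the largest gap left by the $r$ coordinates of $q$, and smooth across the cut.

**Lemma 3.2.** *There is $\eta>0$ such that the following holds. Let $u$ be a $W^{1,2}$ map from a ball to $\operatorname{Sym}^rT^\vee$, with every $Du_a$ symmetric and trace-free almost everywhere. If $\rho^{2-n}\int_{B_\rho}|Du|^2\le\eta$ for all sub-balls, then $u$ is locally Hölder continuous.*

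*Proof.* Rescale a sub-ball to $B_1$, and put $\mathcal E=\int_{B_1}|Du|^2\le\eta$. Choose $q$ with $\int_{B_1}\mathcal G(u,q)^2\le C\mathcal E$. We claim that
$$\int_{B_{1/2}\cap\{\mathcal G(u,q)\ge c\}}|Du|^2\le C\eta^{1/n}\mathcal E.\tag{3.1}$$

Fix a finite Lipschitz partition of unity $\zeta_i$ on $\operatorname{Sym}^rT^\vee$, subordinate to $c$-balls with centres $q_i$. Where $\zeta_i(u)\neq0$, we have $|Du|^2=J(\Psi_{q_i}\circ u)$. Extend $\Psi_{q_i}\circ u$ to a bounded map $v_i$ on $\mathbb R^n$, constant outside $B_2$, with energy at most $C\mathcal E$. This is possible by Almgren's bi-Lipschitz embedding and retraction [DS1, Theorem 2.1].

Let $\zeta$ be a Lipschitz cutoff that is 0 where $\mathcal G(\cdot,q)\le c/2$ and 1 where $\mathcal G(\cdot,q)\ge c$. Let $\phi$ be a cutoff supported in $B_{3/4}$ and equal to 1 on $B_{1/2}$. Put $b_i=\phi\,\zeta(u)\zeta_i(u)$.

We have $\int_{B_1}\zeta(u)^2\le C\eta$. Hence, for every ball of radius $\rho\le1/8$,
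$$\rho^{2-n}\int_{B_\rho}|Db_i|^2\le C\big(\eta+\min(\rho^2,\rho^{2-n}\eta)\big)\le C\eta^{2/n}.$$
Using the Poincaré inequality on these balls, and $\int b_i^2\le C\eta$ on larger ones, we get $\|b_i\|_{BMO}\le C\eta^{1/n}$. The left side of (3.1) is at most $\sum_i\int b_iJ(v_i)$. So (3.1) follows from Lemma 3.1 and Hardy–BMO duality [FS].

Now put $v=\Psi_q\circ u$ and $\mathcal D(\rho)=\int_{B_\rho}|Dv|^2$. We have $Dv=Du$ where $\mathcal G(u,q)<c$, and $|Dv|\le C|Du|$ everywhere. For almost every $\rho<1/2$, let $w$ be a bounded minimizer on $B_\rho$ with the trace of $v$. With $s=C\eta^{1/n}\mathcal E$, (3.1) and (Q1) give
$$\mathcal D(\rho)-s\le\int_{B_\rho}J(v)=\int_{B_\rho}J(w)\le\int_{B_\rho}|Dw|^2\le\frac{\rho\,\mathcal D'(\rho)}{n-2+\alpha}.$$
Thus $\rho^{2-n-\alpha}(\mathcal D(\rho)-s)$ is nondecreasing. Using (3.1) once more,
$$\rho^{2-n}\int_{B_\rho}|Du|^2\le C\big(\rho^\alpha+\rho^{2-n}\eta^{1/n}\big)\mathcal E.$$
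Choose $\rho$, and then $\eta$, so that the right side is at most $\mathcal E/2$. Iteration and Morrey's lemma give Hölder continuity. ∎

**Proof of Theorem 1(b) and (c).** By (2.2), the density $\Theta(x)=\lim_{\rho\to0}\rho^{2-n}\mu(B_\rho(x))$ exists, is bounded, and is upper semicontinuous. The set $Z_0=\{\Theta\ge2^{-n}\eta\}$ is therefore closed and has finite $\mathcal H^{n-2}$ measure. On $Z_0$, the measures $\mu$ and $\mathcal H^{n-2}$ are comparable. The measure $\mu|_{Z_0}$ has positive finite density almost everywhere, so $Z_0$ is rectifiable by Preiss's theorem [P].

Locally put $u'=[u_a-\frac\kappa nx]_a$. By (2.2) and (2.7), Lemma 3.2 applies to $u'$ near every point outside $Z_0$. So $u'$ is continuous there, and on a smaller ball it lifts to $v=\Psi_q\circ u'$. For every bounded competitor $w$,
$$\int|Dv|^2=\int J(v)=\int J(w)\le\int|Dw|^2.$$
Hence $v$ is a Dirichlet minimizer.

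Let $Z$ be the closed set of points near which $u$ is not a sum of analytic sheets that are pairwise disjoint or identical. By (Q2), $Z\setminus Z_0$ is countably $(n-2)$-rectifiable, and hence so is $Z$. Off $Z$, (2.7) says that each sheet is $d\varphi$ with $\Delta\varphi=\kappa$. This proves (b).

If $n=2$, absolute continuity of $\int|Du'|^2$ makes Lemma 3.2 applicable near every point. So $u$ is continuous, and $Z$ is finite by (Q2). Finally, $\operatorname{Im}\big((dx_1+id\xi_1)\wedge(dx_2+id\xi_2)\big)$ restricts to $\kappa\,dx_1\wedge dx_2$ on each sheet. This proves (c). ∎

## 4. Normal frames on elliptic fibres

We turn to Theorem 2. Write $\partial_l=\partial_{y_l}$ and $Y=\tau\partial_1-\partial_2$. In the coordinates $(z,y)$, the commuting fields $Y$ and $\partial_{\bar z}$ span $T^{0,1}$. The eigenvalues of $Y$ on Fourier modes form the lattice $\Pi$.

Call $(\lambda_1,\dots,\lambda_r)$ *non-resonant* if no difference $\lambda_a-\lambda_b$ lies in $\Pi\setminus\{0\}$. A *normal frame* for this tuple is a smooth frame on a fibre, not necessarily unitary, in which
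$$\nabla_Y=Y+\theta,$$
where $\theta$ is a constant matrix with eigenvalues $\lambda_a$. By Atiyah's classification [At], every semistable bundle of degree zero has a normal frame.

Fourier expansion and non-resonance show that two normal frames for the same tuple differ by a constant matrix. Thus $\theta$ and
$$\psi_l=\nabla_{\partial_l}-\partial_l\qquad(l=1,2)$$
are well-defined endomorphisms of the bundle.

If $\theta_0$ has non-resonant eigenvalues, consider the map
$$(v,\theta)\longmapsto(1+v)\theta(1+v)^{-1}-(Yv)(1+v)^{-1}\in L^4,\tag{4.1}$$
where $v\in W^{1,4}$ has mean zero and $\theta$ is constant. Its differential at $(0,\theta_0)$ is $(\dot v,\dot\theta)\mapsto\dot\theta-(Y+\operatorname{ad}\theta_0)\dot v$, which is invertible. So every operator near $Y+\theta_0$ has a normal frame $1+v$. By elliptic regularity, this frame is smooth and depends smoothly on smooth parameters, including $\tau$.

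Now take a holomorphic bundle over $f^{-1}D$ that is semistable of degree zero on each fibre. Locally in $z$, choose a smooth family of normal frames and write $\nabla_{\bar z}=\partial_{\bar z}+a$. Integrability gives $Ya+[\theta,a]=\partial_{\bar z}\theta$. By non-resonance, $a$ is independent of $y$. This has two consequences.

First, $\theta$ is a holomorphic endomorphism. In particular, the spectral values are locally the roots of a monic polynomial with holomorphic coefficients.

Second, $\partial_1$ commutes with $\nabla_Y$ and $\nabla_{\bar z}$. Therefore
$$\bar\partial_A\psi_1=-\iota_VF,\qquad V=(\partial_1)^{1,0}.\tag{4.2}$$

The next estimate does not deteriorate when spectral values collide.

**Lemma 4.1.** *Let $\tau_k$ converge in the upper half-plane. Let $A_k$ be unitary connections on a degree zero bundle over $\mathbb R^2/\mathbb Z^2$, with $\|F_{A_k}\|_\infty\to0$. Suppose their spectral values $\lambda_{k,a}$ converge to a non-resonant tuple. For large $k$ there are normal frames in which the Hermitian metric is uniformly equivalent to the standard one, and*
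$$|\theta|+\|\psi_1\|_{L^2}+\|\psi_2\|_{L^2}\le Cs_k,\qquad s_k=\max_a|\lambda_{k,a}|+\|F_{A_k}\|_\infty^{1/2}.$$

Semistability is automatic for large $k$, because Chern–Weil theory bounds the degree of every holomorphic subbundle by $C\|F\|_\infty<1$.

*Proof.* It suffices to prove the assertion along a subsequence of any given subsequence. By Uhlenbeck compactness, we may assume that $A_k$ converges in $C^0$ to a constant diagonal connection $A_0$. After a diagonal gauge transformation, $\theta_0=A_0(Y)$ is non-resonant.

Inverting (4.1) gives frames with $v\to0$ and $\theta\to\theta_0$. Hence the eigenvalues of $\theta_0$ are congruent to the limits of the $\lambda_{k,a}$. After another diagonal gauge transformation we may assume they are equal. By non-resonance, $\theta$ then has eigenvalues exactly $\lambda_{k,a}$ for large $k$. This proves the lemma if $s_k$ is bounded below.

Suppose $s_k\to0$, so that $A_0=0$. By the implicit function theorem we may impose $d^*A=0$, still with $A\to0$ in $L^4$. Split $A=A^c+A^\perp$ into its constant and mean-zero parts. The mean-zero part of $F=dA+A\wedge A$ gives
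$$\|A^\perp\|_{L^4}\le C\|dA^\perp\|_{L^2}\le C\|F\|_\infty+C\|A\|_{L^4}\|A^\perp\|_{L^4}.$$
Thus $\|A^\perp\|_{L^4}\le C\|F\|_\infty$. The constant part then gives $|[A_1^c,A_2^c]|\le C\|F\|_\infty$.

Put $a^c=\tau A_1^c-A_2^c$. Then $|A^c|\le C|a^c|$ and $[a^c,(a^c)^*]=(\tau-\bar\tau)[A_1^c,A_2^c]$. The inverse of (4.1) is Lipschitz and sends $a^c$ to $(0,a^c)$. Hence
$$\|v\|_{W^{1,4}}+|\theta-a^c|+|[\theta,\theta^*]|\le C\|F\|_\infty.$$
A normal nilpotent matrix is zero. By compactness and homogeneity, every $r\times r$ matrix therefore satisfies
$$|\theta|\le C_r\big(\text{spectral radius of }\theta+|[\theta,\theta^*]|^{1/2}\big).$$
So $|\theta|+|A^c|\le Cs_k$. The bound on $\psi_l=(1+v)^{-1}(A_l(1+v)+\partial_lv)$ follows. ∎

## 5. Local splitting

In this section $g_k$ is the exactly semi-flat metric of $\chi_k+\varepsilon^2dy_1\wedge dy_2$, and norms of tensors refer to $g_k$. On the cover $D\times\mathbb R^2$, in the coordinates $(z,y'=\varepsilon y)$, these metrics are uniformly positive and bounded in $C^\infty$. Interior estimates are applied on this cover. In particular, for an ASD connection and $M\ge1$, the bound $|F|\le CM^2$ implies $|\nabla^lF|\le C_lM^{l+2}$ in the interior.

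Write $A_k\approx A_k'$ if, after unitary identifications, $|\nabla_{A_k}^l(A_k-A_k')|\to0$ locally uniformly over $D$ for every $l$. This is an equivalence relation, compatible with direct sums and with tensoring by line bundles.

We use Donaldson's theorem [D]: for a holomorphic bundle on a compact Kähler manifold with nonempty boundary, every Hermitian metric on the boundary extends to a metric with $\Lambda F=0$.

**Lemma 5.1.** *Let $M=M_k\to\infty$. Let $h,\tilde h$ be metrics on a holomorphic bundle over $f^{-1}\overline D$, with*
$$|\nabla^lF_h|\le C_lM^{l+2},\qquad|\nabla^l\Lambda F_h|=O(M^{-\infty}),\qquad\Lambda F_{\tilde h}=0.$$
*If $H=h^{-1}\tilde h$ is $1+O(M^{-\infty})$ on the boundary, then the Chern connections satisfy $A_h\approx A_{\tilde h}$.*

*Proof.* We have $\Delta\log\operatorname{tr}H^{\pm1}\ge-C|\Lambda F_h|$ by [Si, Lemma 3.1]. The maximum principle, with a multiple of $|z|^2$ as barrier, gives $\operatorname{tr}H+\operatorname{tr}H^{-1}-2r=O(M^{-\infty})$. So $H=1+O(M^{-\infty})$ everywhere.

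Rescale an interior ball of radius $1/M$ to unit size, and choose a gauge in which $A_h$ is bounded in $C^\infty$. The equation $\Lambda\bar\partial(H^{-1}\partial_hH)=-\Lambda F_h$ gives $|\Delta H|\le C(1+|dH|^2)$ for the matrix entries.

We claim that $\operatorname{dist}(\cdot,\partial)\,|dH|$ is bounded on this ball. Otherwise, at its maximum points $K=|dH|\to\infty$, and $|dH|\le2K$ within distance $1/K$. The Poisson gradient estimate on a ball of radius $s/K$ gives
$$K\le CK\big(s^{-1}\operatorname{osc}H+s\big).$$
This is impossible for small fixed $s$ and large $k$, which proves the claim.

Elliptic estimates now bound all derivatives of $H$ in the interior. Interpolation makes every derivative of $H-1$ of order $O(M^{-\infty})$, and this survives scaling back. Identifying the two Hermitian bundles by $H^{1/2}$ proves the lemma. ∎

**Proposition 5.2.** *Let $A_k$ be ASD connections over $f^{-1}D$, of degree zero on the fibres, with $\varepsilon^2\sup|F|\to0$. Suppose that their spectral values are holomorphic functions $\lambda_{k,a}$ converging uniformly to an everywhere non-resonant tuple, and that*
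$$\sup_D|\lambda_{k,a}-\lambda_{k,b}|\le C\inf_D|\lambda_{k,a}-\lambda_{k,b}|\quad\text{for all }a,b.\tag{5.1}$$
*Pass to a subsequence along which each $\varepsilon^{-1}\sup|\lambda_a-\lambda_b|$ is bounded or tends to infinity. Let $I$ run over the classes of indices for which it is bounded, and let $\mu_I$ be the mean of the $\lambda_a$ with $a\in I$. Then, on any smaller disc and along a subsequence,*
$$A_k\approx\bigoplus_IL_{\mu_I}\otimes A_{k,I},$$
*where $A_{k,I}$ is ASD, has spectral values $\lambda_a-\mu_I$ for $a\in I$, and satisfies $|\nabla^lF_{A_{k,I}}|\le C_l$ for all $l$.*

*Proof.* We use induction on the rank, shrinking $D$ slightly finitely many times. Lemma 4.1 holds uniformly over compact subsets of $D$, as one sees by applying it along arbitrary convergent sequences $z_k$.

Tensoring by the line bundle $L_{-\frac1r\sum\lambda_a}$, whose curvature is $O(\varepsilon^{-1})$, we may assume $\sum\lambda_a=0$. Put
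$$\delta=\max_a\sup_D|\lambda_a|,\qquad N=\delta/\varepsilon,\qquad m(z)=\sup_{f^{-1}(z)}|F|.$$
We may assume that $N$ is bounded or tends to infinity.

**Step 1: on compact subsets, $m=O(1)$ if $N$ is bounded, and $m=o(N^2)$ if $N\to\infty$.**

The $(1,0)$-form $\sigma=dy_1+\tau\,dy_2$ satisfies $\sigma(V)=1$ and $|\sigma|+|d\sigma|\le C/\varepsilon$. By (4.2), the Bianchi identity and type considerations,
$$|F|^2\,d\mathrm{vol}=\operatorname{tr}(F\wedge F)=\sigma\wedge\iota_V\operatorname{tr}(F\wedge F)=-2\sigma\wedge d\operatorname{tr}(\psi_1F).$$
Multiply by $\phi^2$, where $\phi$ has compact support in $D$, and integrate by parts. Lemma 4.1 gives $\int_T|\psi_1|^2\le C(\delta^2+\varepsilon^2m)$. The Cauchy–Schwarz inequality therefore yields
$$\int_D\phi^2\int_T|F|^2\le C\int_D(|d\phi|^2+\phi^2)(N^2+m).\tag{5.2}$$

If the assertion fails, there are points $z_k$ in a compact set with $m(z_k)\to\infty$ and $m(z_k)\ge cN^2$. The standard point-picking lemma gives nearby points $z_k'$ and radii $\rho\to0$ such that
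$$M^2:=m(z'_k)\ge m(z_k),\qquad M\rho\to\infty,\qquad m\le4M^2\ \text{ on }D_\rho(z_k').$$

Near $z_k'$ we have $|\nabla F|\le CM^3$. The fibres have diameter $O(\varepsilon)=o(1/M)$. Thus $|F|\ge M^2/2$ on every fibre over $D_{c/M}(z_k')$.

In (5.2), take the logarithmic cutoff equal to 1 on $D_{1/M}(z_k')$ and 0 outside $D_\rho(z_k')$. We obtain
$$cM^2\le CM^2\Big(\frac1{\log(M\rho)}+\rho^2\Big),$$
a contradiction.

Step 1 proves the proposition when $N$ is bounded, which includes rank one. Assume from now on that $N\to\infty$.

**Step 2: an almost orthogonal splitting.**

By (5.1), along a subsequence the spectral values split into two nonempty groups that stay at distance at least $c\delta$ from each other throughout $D$. For one group, take those $\lambda_a$ with $\lambda_a-\lambda_1=o(\delta)$. Each class $I$ lies in one of the groups.

Let $\pi$ be the spectral projection of $\theta$ for the first group. It is holomorphic and splits $E=E'\oplus E''$. Step 1 and Lemma 4.1 give $|\theta|\le C\delta$, so $|\pi|\le C$.

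For a section $s$ of $\operatorname{Hom}(E',E'')$ on a fibre,
$$\|\nabla_Ys\|_{L^2}\ge c\delta\|s\|_{L^2}.\tag{5.3}$$
To see this, expand in Fourier modes in a normal frame. On the constant mode, $\operatorname{ad}\theta$ has norm at most $C\delta$ and eigenvalues of modulus at least $c\delta$, so its inverse has norm at most $C/\delta$. On the other modes, the inverse of $Y+\operatorname{ad}\theta$ is uniformly bounded by non-resonance.

Relative to $E'\oplus(E')^\perp$, write
$$\pi=\begin{pmatrix}1&p\\0&0\end{pmatrix},\qquad q=|p|^2=|\pi|^2-\operatorname{rank}E'.$$
The section $s=(1-\pi)\pi^*\pi$ has lower left block $p^*$, so $|s|^2\ge q$. Since $\pi$ is holomorphic, $\nabla_Ys=(1-\pi)(\nabla_Y\pi^*)\pi$, which has norm at most $C\varepsilon|\nabla\pi|$. Thus (5.3) gives
$$\int_T|\nabla\pi|^2\ge cN^2\int_Tq.$$

Because $\pi$ is holomorphic and $\Lambda F=0$, the Bochner formula is $\Delta q=2|\nabla\pi|^2$. Fibre translations are isometries, so $\bar q=\int_Tq$ satisfies $\Delta_{\chi_k}\bar q\ge cN^2\bar q$. It is also bounded. Comparison with exponential barriers gives $\bar q\le Ce^{-cN}$ on a smaller disc. The mean value inequality for the subharmonic function $q$ on the cover then gives $q\le Ce^{-cN}$.

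**Step 3: induction.**

Over a smaller closed disc, solve the Dirichlet problems on $E'$ and $E''$, using the restrictions of the original metric $h$ as boundary values. Let $\tilde h$ be the direct sum of the solutions. By Step 2, $h^{-1}\tilde h=1+O(e^{-cN})$ on the boundary.

Lemma 5.1 with $M=N$ gives $A_k\approx A_k'\oplus A_k''$. Both summands are ASD, have curvature $o(\varepsilon^{-2})$, and inherit the hypotheses on spectral values. The induction hypothesis applies to each. ∎

## 6. Proof of Theorem 2

Over a chart we replace $A_k$ by the ASD connection $A_k-ib$. This does not change the connection on $\operatorname{End}E$, which therefore has a global holomorphic structure for each $k$.

### 6.1 Removing bubbles

The energy $\int|F_{A_k}-i\beta|^2$ is a topological constant. Push the energy measures forward to $B$ and take a weak limit. Let $S_1$ be the finite set consisting of the critical values of $f$ and the atoms of mass at least $8\pi^2$. We claim that
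$$\varepsilon^2|F_{A_k}-i\beta|\to0\quad\text{locally uniformly over }B\setminus S_1.\tag{6.1}$$

Otherwise, point-picking and rescaling by a factor at least $c/\varepsilon$ produce a non-flat ASD connection with energy less than $8\pi^2$. It is defined either on $\mathbb R^4$ or on a flat $\mathbb R^2\times T^2$, in the latter case with degree zero on $T^2$. On $\mathbb R^4$ the energy lies in $8\pi^2\mathbb Z$ by removal of singularities.

The same holds on $\mathbb R^2\times T^2$ by Wehrheim's argument [W], which we recall. Let $\mathcal E(R)$ be the energy over the disc of radius $R$. Choose $R_i\to\infty$ with $R_i\mathcal E'(R_i)\to0$. The boundary connections, viewed on a fixed $T^3$, have curvature tending to zero in $L^2$. Modulo gauge, they subconverge weakly in $W^{1,2}$ to a flat connection. A flat unitary connection on $T^3$ is a sum of flat line bundles, so its Chern–Simons invariant vanishes modulo $8\pi^2$. Stokes' theorem gives $\mathcal E(\infty)\in8\pi^2\mathbb Z$.

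Both cases are contradictory, which proves (6.1).

### 6.2 A degree bound for differences of spectral values

This is a version of the spectral cover construction of [FMW]. Let $o\subset X$ be the section, and use it to identify each smooth fibre with its Jacobian. On $X\times_BX$ put $\mathcal P=\mathcal I_\Delta\otimes p_1^*\mathcal O(o)$, and define
$$\mathcal R^i=R^ip_{2*}\big(p_1^*\operatorname{End}E\otimes\mathcal P\big).$$

By (6.1), all fibres over a given compact subset of $B\setminus S_1$ are semistable for large $k$. Over this set, base change shows that the support of $\mathcal R^1$ consists exactly of the differences $\lambda_a-\lambda_b$. In particular, $\mathcal R^0$ and $\mathcal R^1$ have generic rank zero. The sheaf $\mathcal R^0$ is torsion-free, since $p_2$ is flat and $\mathcal P$ is a subsheaf of a line bundle. So $\mathcal R^0=0$.

By Grothendieck–Riemann–Roch on $X\times X$, the class $c_1(\mathcal R^1)\in H^2(X,\mathbb Q)$ is independent of $k$. It is represented by the one-dimensional part of $\operatorname{supp}\mathcal R^1$, with positive multiplicities. Hence the union $C_k$ of the horizontal components of this support has bounded projective degree.

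Fix a rational function $t$ on $X$ that vanishes to first order along $o$. Let $K$ be the support of its divisor. Let $S_2$ be the image in $B$ of the points where $o$ meets the other components of $K$.

By Bézout's theorem, the components of $C_k$ not contained in $K$ meet $K$ in a bounded number of points, and $t$ has bounded degree on each of them. Along a subsequence, the images of these intersection points converge to a finite set $S_3$. Put
$$S=S_1\cup S_2\cup S_3.$$

### 6.3 Verifying the spectral hypotheses

Take a chart $D$ whose closure avoids $S$. For large $k$, no component of $C_k$ other than $o$ meets $o$ over $D$. So distinct branches of spectral values never meet there, and they lift to single-valued holomorphic functions $\lambda_a=i(\tau\xi_{a,1}-\xi_{a,2})$.

The graph of $\lambda_a-\lambda_b$ lies in $C_k$ and so has bounded area. As it is holomorphic, $\int_D|d(\xi_a-\xi_b)|^2\le C$. Up to a constant, $\sum_a\xi_a$ is the fibre average of the vertical part of $-i\operatorname{tr}A_k$. Its derivatives are therefore averages of mixed curvature components, and the energy bound gives $\int_D|d\sum_a\xi_a|^2\le C$.

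It follows that each $d\xi_a$ is bounded in $L^2$. After lattice translations, the holomorphic functions $\lambda_a$ are bounded in $L^2$. We may assume that they converge locally uniformly.

Consider a pair $a,b$. If $\lambda_a\equiv\lambda_b$ modulo $\Pi$ along the subsequence, choose equal lifts. If the limit of $\lambda_a-\lambda_b$ never lies in $\Pi$, then (5.1) is immediate on smaller discs.

In the remaining case, the limit lies in $\Pi$ at some $z_0\in D$. Since $\overline D$ avoids $S_2$, there is a fixed tube around $o$ on which $|t|$ is comparable to the fibre coordinate $|\lambda|$. For large $k$ the graph of $\lambda_a-\lambda_b$ enters this tube, so it is not contained in $K$. Therefore
$$g=t\circ(\lambda_a-\lambda_b)$$
is holomorphic and nowhere zero on $D$. It is either constant or takes each value at most $d$ times, with $d$ independent of $k$.

The image of $\log g$ contains no disc of radius greater than $\pi d$, since such a disc contains $d+1$ points congruent modulo $2\pi i$. By Bloch's theorem, $|g'/g|\le C$ on smaller discs. So $|g|$ is comparable to $|g(z_0)|$ there, and $g(z_0)\to0$. By connectedness the graph stays in the tube. Choosing lifts with $\lambda_a-\lambda_b\to0$, we obtain (5.1).

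These choices make congruent limits equal, so the limiting tuple is non-resonant.

Finally, solve the Dirichlet problem for the exactly semi-flat metric $\chi_k+\varepsilon^2dy_1\wedge dy_2$, keeping the holomorphic structure and the boundary values of the Hermitian metric. By (6.1) and asymptotic semi-flatness, Lemma 5.1 applies with $M=1/\varepsilon$. Proposition 5.2 then applies to the new connections. On a smaller disc we obtain
$$A_k-ib\approx\bigoplus_IL_{\mu_{k,I}}\otimes A_{k,I},\qquad|\nabla^lF_{A_{k,I}}|_{g_k}\le C_l.\tag{6.2}$$

### 6.4 Passing to the limit

Changing coordinates from $y'=\varepsilon y$ to $y$ multiplies components of covariant tensors, and their derivatives, by nonnegative powers of $\varepsilon$. So the bounds in (6.2), and the convergence expressed by $\approx$, also hold in a fixed metric.

By Uhlenbeck compactness, the $A_{k,I}$ subconverge smoothly modulo gauge. The $L_{\mu_{k,I}}$ converge as well. A diagonal argument and the usual patching of gauges [DK, §4.4.2] prove (a).

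For (b), fix $I$. Let $U_1,U_2$ be the holonomies of $A_{k,I}$ around the coordinate circles, and put $e_l=\varepsilon^{-1}\partial_l$. Lemma 4.1 gives $\|\psi_l\|_{L^2}\le C\varepsilon$ on each fibre. Hence $U_l=1+O(\varepsilon)$ on some circle in each fibre. By (2.3) and (6.2), all positive-order $g_k$-covariant derivatives of $U_l$ are $O(\varepsilon)$. Consequently
$$\Phi_l=\varepsilon^{-1}\log U_l$$
is well defined and bounded with all derivatives, and
$$\nabla_v\Phi_l=F(v,e_l)+O(\varepsilon)\quad(|v|_{g_k}\le1),\qquad\nabla_{e_1}\Phi_2=[\Phi_1,\Phi_2]+O(\varepsilon).\tag{6.3}$$
The first identity is (2.3). The second follows from Taylor's formula along the first circle, which reads $U_1\Phi_2U_1^{-1}=\Phi_2+\varepsilon\nabla_{e_1}\Phi_2+O(\varepsilon^2)$.

The determinant of $A_{k,I}$ has spectral value zero and fibre curvature $O(\varepsilon^2)$. Its holonomies are therefore $1+O(\varepsilon^2)$, and so $\operatorname{tr}\Phi_l\to0$.

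The limit of $A_{k,I}$ has trivial fibre holonomy and satisfies $\iota_{\partial_l}F=0$. It is thus the pullback of a bundle with connection $(W_I,\nabla^I)$ on $D$. The $\Phi_l$ subconverge to trace-free endomorphisms $\Phi_{I,l}$, which are parallel on fibres and so descend to $W_I$.

By (6.3), the horizontal, mixed and vertical curvature components in the coordinates $(z,y')$ converge to
$$F_{\nabla^I},\qquad\nabla^I\Phi_{I,l},\qquad[\Phi_{I,1},\Phi_{I,2}].$$
These are the curvature components of $\nabla^I+\sum_l\Phi_{I,l}\,dy_l'$, which is therefore ASD. In rank one the trace-free $\Phi_{I,l}$ vanish, and the ASD equation gives $F_{\nabla^I}=0$. ∎

## 7. Proof of Corollary 3

Let $\beta$ be the constant form cohomologous to $-\frac ir\operatorname{tr}F_{A_k}$. It has type $(1,1)$ for every $\varepsilon_k$, so
$$\beta(\partial_{x_1},\partial_{x_2})=\varepsilon_k^{-2}\beta(\partial_{y_1},\partial_{y_2})\quad\text{for all }k.$$
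Both sides must vanish. Thus $E$ has degree zero on the fibres, and locally $\beta=db$ with $b=\sum\beta_{jl}x_j\,dy_l$. The form $F_{A_k}-i\beta$ is primitive of type $(1,1)$, hence ASD.

In the complex coordinates $x_1+ix_2$ and $y_1-iy_2$, the manifold $X$ is a product of elliptic curves with the same orientation, and the given metrics are semi-flat. Theorem 2 gives the smooth convergence.

It remains to glue the local data. Let $P_I$ be the orthogonal projections of the splitting (6.2), and regard the $\Phi_{I,l}$ of §6.4, before taking the limit, as endomorphisms of $E$. In lattice coordinates, the holonomies of $A_k$ satisfy
$$U_l=\sum_Ie^{i\xi_{I,l}}(P_I+\varepsilon\Phi_{I,l})+o(\varepsilon),$$
where $\xi_I\in T^\vee$ includes the contribution of $b$. Up to labelling, the $\xi_I$ do not depend on the chart. For $I\ne J$, their distance divided by $\varepsilon$ tends to infinity.

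Let primes denote the data from an overlapping chart, and compute $P_IU_lP_J'$ using both expansions. For $I\ne J$ this gives $P_IP_J'\to0$, so the limiting projections agree. For $I=J$ it then shows that the limiting endomorphisms $\Phi_{I,l}$ agree.

The limiting summands thus form the sheets of a covering $\Sigma\to B\setminus S$. Their restrictions to $y=0$ define a Hermitian bundle $(W,\nabla,\Phi)$ on $\Sigma$. The holonomies converge smoothly, so $u$ consists of the limits of the $\xi_I$, with multiplicities $\operatorname{rank}W_I$. By (2.7), these limits define a Lagrangian immersion of $\Sigma$.

In the original Euclidean coordinates, the equations of Theorem 2(b) are
$$F_\nabla(\partial_{x_1},\partial_{x_2})=[\Phi_1,\Phi_2],\qquad\nabla_1\Phi_2=\nabla_2\Phi_1,\qquad\nabla_1\Phi_1+\nabla_2\Phi_2=0.$$
The first two say that $\nabla+i(\Phi_1dx_1+\Phi_2dx_2)$ is flat. The third says that the metric is harmonic. On a sheet of multiplicity one, $W$ has rank one and $\Phi=0$, so the flat connection is unitary. ∎
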